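\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,fullpage,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Scaling limits for simple random walks on\\high-dimensional invasion percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study invasion percolation on $\Z^d$ when $d$ is large, or when $d>6$ and the lattice is sufficiently spread out. We prove that the invasion cluster, with its graph distance, effective resistance, volume measure and embedding in space, has a scaling limit. The limit is an infinite chain of Brownian continuum random trees, mapped into $\mathbb{R}^d$ by a tree-indexed Brownian motion. It is not the tree associated with the incipient infinite cluster. We deduce that the simple random walk on the invasion cluster, with time rescaled by $n$ and space by $n^{1/6}$, converges to the Brownian motion on this embedded tree.
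\end{abstract}

\section{Introduction}

When a sequence of graph trees converges to a sufficiently regular measured real tree, the associated simple random walks converge to the Brownian motion on the limit. This was proved by Croydon \cite{Cr10}, and later extended to general trees \cite{ALW} and to graphs converging in the resistance metric \cite{Cr18}. A main purpose of these results is to describe diffusion in critical lattice media. For Bernoulli percolation this aim has recently been achieved. Blanc-Renaudie and Hutchcroft \cite{BH} showed that large critical clusters in high dimensions converge to the embedded Brownian continuum random tree, and Cabezas, Croydon and Fribergh \cite{CCF} obtained the limit of the simple random walk. The planar case is treated in \cite{DMMY}.

In those works the parameter is set to $p_c$ and the cluster is conditioned to be large. Invasion percolation \cite{WW}, the basic model of slow fluid displacement in a porous medium, grows an infinite critical object without any tuning or conditioning. Van der Hofstad conjectured that for $d>6$ it has the same scaling limit as the incipient infinite cluster (\cite{vdH}, Conjecture 6.1). Angel, Goodman, den Hollander and Slade \cite{AGHS} then showed that the two objects scale differently on a regular tree, where the limit of the invasion cluster was found by Angel, Goodman and Merle \cite{AGM}. In the plane, a scaling limit is constructed in \cite{GPS}, and the walk is shown to be subdiffusive in \cite{DHS}. In high dimensions, the recent article \cite{MSF} proves that a vertex $x$ is invaded with probability of order $|x|^{4-d}$. In this article we identify the scaling limit of the high-dimensional invasion cluster, and of the random walk on it.

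The invasion cluster is a chain of finite percolation clusters, called ponds, joined by single edges, called outlets. On a tree, the ponds are independent given the weights of the outlets. On $\Z^d$, each pond has to avoid all the earlier ones. The earlier ponds span every smaller scale, and the new pond starts on their boundary. Thus the first difficulty is to show that the invaded region never becomes dense enough to obstruct its own growth. We do this with two inequalities: a sparse region soon stops accepting edges of large weight (Lemma \ref{touch}), and a region that has accepted few such edges is sparse (Proposition \ref{apriori}). The resulting bootstrap closes exactly when $d>6$. The second difficulty is that the past still has an effect of order one on the next pond. We show that, asymptotically, it only multiplies the law of that pond by a constant, which cancels when the invasion is required to continue (Proposition \ref{onestep}). This has to be proved for the resistance metric, even though for $d\leq 8$ we do not exclude that the past touches the new pond many times.

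To state the results, fix $d>6$ and $L\geq1$, and join $x,y\in\Z^d$ when $0<\|x-y\|_1\leq L$. Let $(U_e)$ be independent $U[0,1]$ edge weights. Starting from the origin, repeatedly add the edge of smallest weight that meets the current graph and does not belong to it. The union of these graphs is the invasion cluster $\cI$. Write $d_\cI$ for its graph distance, $R_\cI$ for its effective resistance with unit conductances, $\mu_\cI$ for its counting measure, and $\mu_\cI^{\deg}$ for its degree measure.

We make the same hypotheses as \cite{BH,CCF}. They concern critical Bernoulli percolation only.
\begin{itemize}
\item[(A)] $|x|^{d-2}\bP_{p_c}(0\leftrightarrow x)$ converges to a limit in $(0,\infty)$ as $|x|\to\infty$.
\item[(B)] There is a probability measure $\nu$ such that $\bP_{p_c}(E\cap E'_x\,|\,0\leftrightarrow x)\to\nu(E)\nu(E')$ as $|x|\to\infty$, for all cylinder events $E,E'$. Here $E'_x$ is the translate of $E'$ by $x$.
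\end{itemize}
Both are known to hold when $d$ is large, and for every $d>6$ when $L$ is large (see \cite{BH}, Section 1.3). The measure $\nu$ is the law of the incipient infinite cluster, and we write $\bar D$ for the mean degree of the origin under $\nu$.

Let $\N$ be the It\^o measure on Brownian spatial trees $(T,d_T,\mu_T,\phi_T,\rho_T)$, normalised as in \cite{BH}. Thus the branching mechanism is $u^2/2$, and the total mass $m=\mu_T(T)$ has density $(2\pi)^{-1/2}m^{-3/2}$. Given the tree, $\phi_T:T\to\mathbb{R}^d$ is a tree-indexed Brownian motion that vanishes at $\rho_T$ and has covariance $I/d$ per unit length. Let $(\lambda_i,T_i,x_i)$ be the points of a Poisson process with intensity
\begin{equation}\label{intensity}
\one_{\{\lambda>0\}}\,d\lambda\; e^{-\lambda^2m/2}\,\N(dT)\,\mu_T(dx).
\end{equation}
In other words, the $\lambda_i$ have intensity $d\lambda/\lambda$, the tree $T_i$ is a Brownian spatial tree whose mass is the square of an $N(0,\lambda_i^{-2})$ variable, and $x_i$ is a uniform point of $T_i$. Arrange the trees in decreasing order of $\lambda_i$, and identify each $x_i$ with the root of the next tree. Given $\lambda_i$, the diameter, spatial diameter and mass of $T_i$ have means proportional to $\lambda_i^{-1}$, $\lambda_i^{-1/2}$ and $\lambda_i^{-2}$. They are therefore summable over $\lambda_i>1$, and the chain is completed by a single point $\rho$ at the end $\lambda=\infty$. We obtain a one-ended locally compact real tree $(\cT,d_\cT)$ with a measure $\mu_\cT$. Translates of the maps $\phi_{T_i}$ combine into a continuous map $\phi:\cT\to\mathbb{R}^d$ with $\phi(\rho)=0$.

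In our first result, $C_{\rm chem}$, $C_{\rm res}$ and $C_{\rm vol}$ are the constants of \cite{BH}, Theorem 1.6. The topology is the spatial Gromov-Hausdorff-vague topology of \cite{Cr18}, Section 7.

\begin{thm}\label{geom}
Suppose that $d>6$ and that (A) and (B) hold. As $\ep\to0$,
\[\left(\cI,\ \frac{\ep\, d_\cI}{C_{\rm chem}},\ \frac{\ep^2\mu_\cI}{C_{\rm vol}},\ x\mapsto\ep^{1/2}x,\ 0\right)\rightarrow(\cT,d_\cT,\mu_\cT,\phi,\rho)\]
in distribution. This convergence holds jointly with the one, to the same limit, in which $d_\cI/C_{\rm chem}$ is replaced by $R_\cI/C_{\rm res}$ and $\mu_\cI$ by $\mu_\cI^{\deg}/\bar D$.
\end{thm}

Let $(X_k)_{k\geq0}$ be the discrete time simple random walk on $\cI$ started from $0$. Let $X^\cT$ be the Brownian motion on $(\cT,\mu_\cT)$ started from $\rho$. We normalise it as in \cite{CCF}, so that on an interval with Lebesgue measure its generator would be $d^2/dx^2$.

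\begin{thm}\label{walk}
Suppose that $d>6$ and that (A) and (B) hold, and set $C_*=\bar DC_{\rm res}C_{\rm vol}$. The conditional law given $\cI$ of
\[\left(n^{-1/6}X_{\lfloor C_*nt\rfloor}\right)_{t\geq0}\]
converges in distribution to the conditional law of $(\phi(X^\cT_t))_{t\geq0}$ given $(\cT,\phi)$, as a random probability measure on $D(\mathbb{R}_+,\mathbb{R}^d)$. The convergence is joint with that of Theorem \ref{geom} for $\ep=n^{-1/3}$. In particular, the annealed laws converge.
\end{thm}

The chain $\cT$ is the continuum form of the pond structure found on trees in \cite{AGK,AGHS,AGM}. Thus the lattice model behaves as the regular tree suggests, and not as the incipient infinite cluster does; we compare the two limits at the end of the article. The geometry of a single critical cluster is an input to our argument, taken from the preprints \cite{BH,CCF}. All the estimates that we need for the invasion are proved here.

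In Section \ref{near}, we recall these inputs and extend them to near-critical clusters. Section \ref{inv} contains the estimates for the invasion. In Section \ref{obst}, we study a cluster that grows beside a sparse obstacle. Theorems \ref{geom} and \ref{walk} are proved in Section \ref{conv}.

\section{Near-critical clusters}\label{near}

Call an edge $p$-open if $U_e<p$. For $S\subseteq\Z^d$, let $\bP_p^S$ be the law of $p$-percolation on the lattice with the vertices of $S$ deleted. We write $\cC=\cC(v)$ for the cluster of $v$, viewed as a rooted graph, $|\cC|$ for its number of vertices, $B(v,r)$ for its intrinsic balls, and $\rad$ for the supremum of intrinsic distances from $v$. As usual $\tau_p(x)=\bP_p(0\leftrightarrow x)$, $\chi(p)=\sum_x\tau_p(x)$ and $\theta(p)=\bP_p(0\leftrightarrow\infty)$. Set $\la x\ra=\max\{1,|x|\}$. Unless stated otherwise, $c$ and $C$ depend only on the lattice.

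By (A), the convolutions $\tau_{p_c}^{*j}(x)$ are at most $C\la x\ra^{2j-d}$ for $j=1,2,3$. In particular the triangle condition holds. We use the following known bounds:
\begin{align}
&\chi(p_c-s)\leq C/s,\qquad \theta(p_c+s)\geq cs,\label{mf}\\
&\bP^S_{p_c}(\rad\geq r)\leq C/r,\qquad \bE^S_{p_c}|B(v,r)|\leq Cr,\label{kn}\\
&\bP_{p_c-s}(0\leftrightarrow\{x:|x|\geq r\})\leq Cr^{-2}e^{-c\sqrt s\,r}\qquad(0\leq s\leq p_c/2).\label{hms}
\end{align}
Here $r\geq1$ and $S$ is arbitrary. See \cite{AN,AB} for (\ref{mf}), \cite{KN} for (\ref{kn}), and \cite{HMS}, Theorem 1.2, for (\ref{hms}).

Suppose that, whenever an event $E$ occurs, there are at most $r$ open edges such that $E$ survives the closing of any set of other edges. Thinning the configuration shows that
\begin{equation}\label{thin}
\bP_p^S(E)\leq(p/p')^r\,\bP^S_{p'}(E),\qquad p'<p.
\end{equation}
This applies to the existence of short open paths, and also to $\{\rad\geq r\}$. The next lemma collects standard consequences. The argument for (b) is due to Nachmias and Peres \cite{NP}.

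\begin{lem}\label{basic}
Let $s\geq0$, $p_c\leq p\leq p_c+s$ and $S\subseteq\Z^d$.\\
(a) We have $\bP^S_p(\rad\geq r)\leq C(r^{-1}+s)$, $\bP_p^S(|\cC|\geq k)\leq C(k^{-1/2}+s)$, and $\tau_p(x)\leq C(\la x\ra^{2-d}+s^2)$.\\
(b) If $r\geq Csk$, then $\bP_p^S(\rad\geq r,\,|B(v,r)|\leq k)\leq C(r^{-1}+s)e^{-cr^2/k}$.
\end{lem}
\begin{proof}
By (\ref{thin}), the bounds (\ref{kn}) hold at $p$ for $r\leq\lceil1/s\rceil$. This gives the first claim. The second follows from $\bP(|\cC|\geq k)\leq\bP(\rad\geq r)+\bE|B(v,r)|/k$ with $r=\lceil\sqrt k\wedge s^{-1}\rceil$. For the third, let $r=\lceil1/s\rceil$. Connections of length at most $2r$ contribute at most $C\tau_{p_c}(x)$. If the intrinsic distance from $0$ to $x$ is finite and larger than $2r$, then the cluster of $0$ has radius at least $r$, as does the cluster of $x$ off $B(0,r-1)$. This has probability at most $Cs^2$.

For (b), assume $k\geq r$, and explore the cluster level by level. Call a level thin if it has at most $4k/r$ vertices. Let $\ell=\lceil C_1k/r\rceil$ with $C_1$ large. By (a) and a union bound, from a thin level the cluster continues for $\ell$ more levels with conditional probability at most $1/2$. On the event in question, level $\lceil r/2\rceil$ is reached and at least $r/4-1$ levels in $[r/2,r]$ are thin. Choosing thin levels successively, at least $\ell$ apart, we find at least $r/(4\ell)-2$ consecutive continuations.
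\end{proof}

Let $\K$ be the space of compact rooted metric spaces carrying a finite measure, a continuous map to $\mathbb{R}^d$ and a number $\Delta\geq0$. We give it the rooted Gromov-Hausdorff-Prokhorov-function metric (\cite{CCF}, Section 2.2), plus $|\Delta-\Delta'|$. Let $\K^\bullet$ be the corresponding space with an additional marked point. For a finite connected subgraph $A$ with root $v$, define
\[[A]:=\left(A,\ \frac{\ep\,d_A}{C_{\rm chem}},\ \frac{\ep^2\mu_A}{C_{\rm vol}},\ x\mapsto\ep^{1/2}(x-v),\ v,\ \Delta(A)\right)\in\K,\]
and write $m=\ep^2|A|/C_{\rm vol}$ for its mass. Here $\Delta(A)$ is the sum of two terms. The first is $\ep\max|d_A/C_{\rm chem}-R_A/C_{\rm res}|$. The second is the Prokhorov distance, in the rescaled graph metric, between $\ep^2\mu_A/C_{\rm vol}$ and $\ep^2\mu_A^{\deg}/(\bar DC_{\rm vol})$. We view $\N$ as a measure on $\K$ with $\Delta=0$. The pivotal distance $d_{\rm piv}(x,y)$ is the number of edges whose removal separates $x$ from $y$.

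The following statement combines \cite{BH}, Theorems 1.6, 1.12, 6.1 and Lemma 6.7, with \cite{CCF}, Theorem 1.3. A local function $g$ is a function of finitely many edge states, and $g(x)$ denotes its translate to $x$.

\begin{thm}[\cite{BH,CCF}]\label{input}
There are constants $c_0,C_{\rm piv}\in(0,\infty)$ such that, for every $\delta>0$, the following hold as $\ep\to0$.\\
(a) Restricted to $\{m\geq\delta\}$, the measures $\ep^{-1}\bP_{p_c}([\cC]\in\cdot)$ converge weakly to $c_0\N$.\\
(b) Under $\bP_{p_c}(\cdot\,|\,m\geq\delta)$, we have $\ep\max|d_\cC/C_{\rm chem}-d_{\rm piv}/C_{\rm piv}|\to0$ in probability. Moreover, for each local $g\geq0$, the Prokhorov distance on $[\cC]$ between $\ep^2\sum_{x\in\cC}g(x)\delta_x$ and $\ep^2\nu(g)\mu_\cC$ tends to zero in probability.
\end{thm}

From now on, set
\[p(\lambda):=p_c+b\lambda\ep,\qquad b:=p_c/C_{\rm piv}.\]
If an exploration finds $N_o$ open and $N_c$ closed edges, with $N_o+N_c=O(\ep^{-2})$, then the likelihood ratio of $p(\lambda)$ against $p_c$ is
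\begin{equation}\label{lr}
L_\lambda=\exp\left(\lambda Z-\lambda^2Y+O(\ep)\right),
\end{equation}
where $Z=b\ep(N_o/p_c-N_c/(1-p_c))$, and $Y=\frac12b^2\ep^2(N_o/p_c^2+N_c/(1-p_c)^2)$ is bounded.

\begin{lem}\label{tilt}
Fix $K,\ell,\Lambda$. Let $E\subseteq\{K^{-1}\leq m\leq K\}$ be an event determined by the edges within distance $\ell$ of $\cC$. For $|\lambda|\leq\Lambda$, all $S$ and small $\ep$,
\[\bP^S_{p(\lambda)}(E)\leq C_{K,\ell,\Lambda}\left(\ep\,\bP^S_{p_c}(E)\right)^{1/2}.\]
\end{lem}
\begin{proof}
By (\ref{lr}), $L_\lambda^2\leq CL_{2\lambda}$ on $E$. Hence $\bE^S_{p_c}[L_\lambda^2;E]\leq C\bP^S_{p(2\lambda)}(m\geq K^{-1})\leq C\ep$. Now apply the Cauchy-Schwarz inequality.
\end{proof}

For finite $S$, let $E_S$ be the event that all edges meeting $S$ are closed. Define
\[\kappa(S,v):=\nu(E_{S-v})/\bP_{p_c}(E_{S-v}),\]
which vanishes if $v\in S$. We now identify the near-critical limit. For $\lambda<0$ we do this by pruning, and for $\lambda>0$ by analytic continuation.

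\begin{prop}\label{nearcrit}
Fix $\lambda\in\mathbb{R}$, a finite set $S$ and $v\notin S$. If $f:\K\to\mathbb{R}$ is bounded, continuous and vanishes outside $\{K^{-1}\leq m\leq K\}$ for some $K$, then
\[\ep^{-1}\bE^S_{p(\lambda)}f([\cC(v)])\rightarrow c_0\,\kappa(S,v)\,\N\left[e^{-\lambda^2m/2}f\right].\]
On $\{K^{-1}\leq m\leq K\}$, the approximations in Theorem \ref{input}(b) hold outside events of $\bP^S_{p(\lambda)}$-probability $o(\ep)$.
\end{prop}
\begin{proof}
The last assertion follows from Lemma \ref{tilt}, since $\bP^S_p=\bP_p(\cdot\,|\,E_S)$.

Suppose first that $S=\emptyset$. For every real $\lambda$, the quantity $\ep^{-1}\bE_{p_c}[L_\lambda;K^{-1}\leq m\leq K]$ is bounded. Thus $Z$ has bounded exponential moments of all orders on this event. Pass to a subsequence along which $\ep^{-1}$ times the critical law of $([\cC],Z,Y)$ converges on each such event. Then $\ep^{-1}\bE_{p(\lambda)}f\to Q_\lambda(f)$ for all $\lambda$ and $f$, where $Q_\lambda\ll\N$, $Q_0=c_0\N$, and $\lambda\mapsto Q_\lambda(f)$ is entire. It therefore suffices to identify $Q_\lambda$ for $\lambda<0$. For $\lambda\leq0$ we have $\bP_{p(\lambda)}(m>K)\leq C\ep K^{-1/2}$. So the convergence then extends to $\{m\geq\delta\}$, and on that set $Q_\lambda\to Q_0$ in total variation as $\lambda\uparrow0$.

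Fix $\lambda_2<\lambda_1<0$, and decrease $p$ from $p(\lambda_1)$ to $p(\lambda_2)$, so that each open edge closes at rate $1/p$. Write $\cC_1\supseteq\cC_2$ for the initial and final clusters of $0$. The set $\mathrm{Piv}(x)$ of edges pivotal for $0\leftrightarrow x$ grows until one of its members closes. An edge $e'$ is added to it when an edge $e$ closes such that neither edge was pivotal, but $\{e,e'\}$ separated $0$ from $x$. By Menger's theorem, $e$ and $e'$ then lie on two edge-disjoint open paths between some vertices $a$ and $a'$, and these paths are edge-disjoint from open paths joining $0$ to $a$ and $a'$ to $x$. By the BK inequality, the expected number of such triples $(x,e,e')$ at level $p$ is at most
\[C\chi(p)^2\tau_p^{*4}(0)\leq C\chi(p)^2\sum_y\tau_p(y)\la y\ra^{6-d}\leq C\chi(p)^2\left(R^d+R^{6-d}\chi(p)\right)\]
for every $R\geq1$. By (\ref{mf}), this is $o(\ep^{-3})$. Integrating over $p$, the expected number of added edges, summed over $x$, is $o(\ep^{-2})$. Hence, for any $\zeta>0$, the expected number of $x$ that gain more than $\zeta/\ep$ pivotal edges, or are disconnected by the closing of an added edge, is $o(\ep^{-1})$.

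Condition $\cC_1$ to have mass at least $\delta$, and sample finitely many uniform vertices from it. By the last estimate, with probability tending to one, a sampled vertex belongs to $\cC_2$ exactly when none of its initial pivotal edges closes. Since $d_{\rm piv}(x,y)=|\mathrm{Piv}(x)\triangle\mathrm{Piv}(y)|$, the pivotal distances between the survivors change by $o(1/\ep)$. The initial pivotal edges form a tree, and each closes independently with probability asymptotic to $(\lambda_1-\lambda_2)\ep/C_{\rm piv}$. The mass of $\cC_2$ is recovered from the fraction of survivors in a large sample. Moreover, an element of $\K$ whose measure has full support, and for which $\Delta=0$, is determined by its mass and the distances and positions of an infinite sample. We conclude that $Q_{\lambda_2}$ is obtained from $Q_{\lambda_1}$ by cutting at the points of a Poisson process of rate $\lambda_1-\lambda_2$ per unit length, and keeping the component of the root. Cutting at rate $s$ transforms $\N$ into $e^{-s^2m/2}\N$, the excursion measure for the mechanism $u^2/2+su$ (see \cite{AP,AS}). Letting $\lambda_1\uparrow0$ proves the claim for $S=\emptyset$.

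For general $S$, let $[\cC]_x$ be the rescaled cluster rooted at $x$. By translation invariance,
\[\bE_p\left[\one_{E_S}f([\cC]_v)\right]=\bE_p\Big[\frac1{|\cC|}\sum_{x\in\cC}\one_{E_{S-v+x}}f([\cC]_x)\Big].\]
By tightness and the last assertion of the proposition, we may replace the indicator on the right by $\nu(E_{S-v})$, at a cost of $o(\ep)$. Undoing the re-rooting and dividing by $\bP_p(E_S)$ completes the proof.
\end{proof}

\section{Estimates for the invasion}\label{inv}

Let $v_1=0,v_2,\dots$ be the vertices in the order in which they are invaded, and set $I_k=\{v_1,\dots,v_k\}$. Write $\partial S$ for the set of edges with exactly one endpoint in $S$. Let $e_k=\{x_k,v_{k+1}\}$ be the edge of least weight in $\partial I_k$, and let $w_k$ be its weight. Put $I_0=\emptyset$ and $w_0=1$. Let $\cF_k$ be generated by $v_1,\dots,v_k$ and the weights of the edges meeting $I_k$. Then $w_k$ and $v_{k+1}$ are $\cF_k$-measurable, and given $\cF_k$ all other weights are independent and uniform. If $w_k>p$, then $I_k$ is a union of $p$-clusters, and the invasion stays in the $p$-cluster of $v_{k+1}$ until that cluster is exhausted.

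For $j\geq1$, let $j^-$ be the largest $k<j$ with $w_k>w_j$. Let $A_j$ be the graph formed by the $w_j$-open edges on $I_j\setminus I_{j^-}$, rooted at $v_{j^-+1}$. It is a $w_j$-cluster, and it contains $x_j$. We call $j$ an \emph{outlet} if $w_j>w_i$ for all $i>j$, and then call $A_j$ its \emph{pond}. Since $\theta(p_c)=0$ and $\limsup_kw_k=p_c$ (see \cite{CCN}; this also follows from Proposition \ref{apriori}), there are infinitely many outlets, and their weights decrease to $p_c$. An edge belongs to $\cI$ exactly when it is some $e_k$, or when, for some $k$, it has both endpoints in $I_k$ and weight less than $w_k$. Consequently, $\cI$ consists of the successive ponds, joined in a chain by the outlet edges.

\begin{lem}\label{hazard}
Let $f_k(A,e,u)\geq0$ be $\cF_k$-measurable for each $k\geq0$. Then
\[\bE\sum_{j\geq1}f_{j^-}(A_j,e_j,w_j)=\int_0^1\frac{du}{1-u}\,\bE\sum_{k\geq0}\one_{\{w_k>u\}}\,\bE_u^{I_k}\Big[\sum_{e}f_k(\cC,e,u);\,|\cC|<\infty\Big],\]
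where $\cC=\cC(v_{k+1})$, and $e$ ranges over the edges of $\partial\cC$ that do not meet $I_k$.
\end{lem}
\begin{proof}
There is a $j$ with $(j^-,A_j,e_j)=(k,A,e)$ exactly when $U_e<w_k$, the edges of $A$ have weight less than $U_e$, and all other edges meeting $A$ but not $I_k$ have weight greater than $U_e$. Given $\cF_k$ and $U_e=u<w_k$, this has probability $\bP_u^{I_k}(\cC=A)/(1-u)$.
\end{proof}

Define
\[W_n:=\sqrt n\,\sup_{k\geq n}(w_k-p_c).\]
If $f(S,x)\geq0$ is increasing in $S$, then
\begin{equation}\label{window}
\bE\sum_{n\leq j<2n}\one_{\{w_j>p_c\}}f(I_j,x_j)\leq Cn^{-1/2}\,\bE\Big[W_n\sum_{x\in I_{2n}}f(I_{2n},x)\Big].
\end{equation}
Indeed, weights above $(1+p_c)/2$ occur only when $W_n\geq c\sqrt n$, so their contribution satisfies this bound trivially. For the other weights, apply Lemma \ref{hazard}. For fixed $u$, the clusters appearing there can be realised as the $u$-clusters that the invasion actually fills, and these are disjoint. One of them can end at a time in $[n,2n)$ only if $u<p_c+W_n/\sqrt n$. Integrating over $u$ gives (\ref{window}).

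We measure the density of a finite set by the energies
\[\cE_R(S):=\sum_{x,y\in S:\,|x-y|\geq R}\la x-y\ra^{2-d},\qquad \cE:=\cE_0.\]
A ball of radius $r\geq1$ contains at most $C\min\{r^d,(r^{d-2}\cE(S))^{1/2}\}$ points of $S$. Summing over dyadic $r$, and splitting the sum at $r=\cE(S)^{1/(d+2)}$, we obtain
\begin{equation}\label{beta}
\sup_v\sum_{y\in S}\la y-v\ra^{4-d}\leq C\cE(S)^\beta,\qquad \beta:=\frac4{d+2}<\frac12.
\end{equation}

The next lemma makes quantitative a classical observation \cite{CCN,HPS}: an invasion that often touches an infinite cluster must enter it. We count the contacts by means of Newtonian capacity. For the role of capacity in high-dimensional percolation, see also \cite{ASS}.

\begin{lem}\label{touch}
For all $n,J\geq1$ and $K>0$, we have $\bP(W_n>K,\ \cE(I_n)\leq Jn)\leq Ce^{-cK/\sqrt J}$.
\end{lem}
\begin{proof}
Set $s=\sqrt{J/n}$, $q=p_c+s$ and $q'=p_c+K/\sqrt n$. We may assume that $K\geq2\sqrt J$ and $q'<1$. Let $E$ be the event in the statement, let $\pi=\bP(E)$, and let $\sigma=\min\{k\geq n:w_k>q'\}$. Then $E\in\cF_\sigma$, and $\sigma<\infty$ on $E$. On $E$, let $N$ be the number of edges from $I_\sigma$ to vertices in infinite $q$-clusters.

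Condition on the $q$-configuration. The $q$-closed edges that meet infinite clusters then have independent $U[q,1]$ weights, and these are exposed one after another as the invasion reaches them. On $E$, the set $I_\sigma$ is a union of finite $q'$-clusters. So every such edge exposed by time $\sigma$ lies in $\partial I_\sigma$ and has weight greater than $q'$. Hence $\bP(E,N\geq i)\leq e^{-i(q'-q)}$, and
\begin{equation}\label{upperN}
\bE[N;E]\leq\sum_{i\geq1}\min\{\pi,e^{-i(q'-q)}\}\leq\frac{\pi(1+\log(1/\pi))}{q'-q}.
\end{equation}

For the lower bound, write $S=I_\sigma$ and $\theta^S(y)=\bP^S_q(y\leftrightarrow\infty)$. On $E$, we have $\bE[N|\cF_\sigma]=\sum\theta^S(y)$, where the sum is over edges $\{a,y\}$ with $a\in S$ and $y\notin S$. Decomposing an infinite path at its last exit from $S$, the BK inequality and Lemma \ref{basic}(a) give
\begin{equation}\label{lastexit}
cs\leq\theta(q)\leq C\sum_{\{a,y\}}\left(\la x-a\ra^{2-d}+s^2\right)\theta^S(y),\qquad x\in S.
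\end{equation}
The simple random walk capacity of $I_n$ is at least $cn^2/\cE(I_n)\geq cs^{-2}$. Thus a multiple of its equilibrium measure is a measure $\omega$ on $I_n$ of total mass $cs^{-2}$, with $\sum_x\omega(x)\la x-a\ra^{2-d}\leq C$ for every $a\in\Z^d$. Integrating (\ref{lastexit}) against $\omega$ gives $\bE[N|\cF_\sigma]\geq c/s$ on $E$. Comparing this with (\ref{upperN}) yields $1+\log(1/\pi)\geq cK/\sqrt J$.
\end{proof}

\begin{prop}\label{apriori}
For $n$ a power of two and $R\geq1$,
\[\bE W_n^{3/2}\leq C,\qquad\bE\sum_{0\leq k<n}\one_{\{w_k>p_c\}}\leq C\sqrt n,\]
\[\bE\sum_{1\leq k<n}\one_{\{w_k>p_c\}}\cE(I_k)^\beta\leq Cn^{1/2+\beta}\log(2n),\qquad \bE\,\cE_R(I_n)\leq CnR^{6-d}+Cn^{1/2+\beta}\log(2n).\]
\end{prop}
\begin{proof}
We first show that, for $R\geq0$,
\begin{equation}\label{energy}
\bE\,\cE_R(I_n)\leq Cn\la R\ra^{6-d}+C\,\bE\sum_{1\leq k<n}\one_{\{w_k>p_c\}}\cE(I_k)^\beta.
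\end{equation}
The edges $e_k$ form a tree rooted at $0$, and each invaded $p_c$-cluster is spanned by a $p_c$-open subtree. Suppose that $x,y\in I_n$ lie in the same $p_c$-cluster, and let $v_i$ be their last common ancestor. Then $v_i$ is joined to $x$ and $y$ by edge-disjoint $p_c$-open paths avoiding $I_{i-1}$. Conditioning on $\cF_{i-1}$ and applying the BK inequality, such pairs contribute at most $n\sum_{|z|\geq R}\tau_{p_c}^{*2}(z)\la z\ra^{2-d}\leq Cn\la R\ra^{6-d}$. For any other pair, up to exchanging $x$ and $y$, there is a $k<n$ with $w_k>p_c$ such that $x\in I_k$ and $y$ is in the $p_c$-cluster of $v_{k+1}$. Given $\cF_k$, these pairs contribute at most $C\sum_{x\in I_k}\la x-v_{k+1}\ra^{4-d}$. Now (\ref{beta}) gives (\ref{energy}).

Let $J_n$ be the maximum of $\bE\,\cE(I_l)/l$ over powers of two $l\leq n$. Note that $W_l\leq\sqrt l$ and $1\leq\cE(I_l)/l\leq l$. Splitting according to the dyadic size of $\cE(I_l)/l$, Lemma \ref{touch} gives $\bE W_l^2\leq CJ_l\log^2(2l)$. By (\ref{window}), the Cauchy-Schwarz inequality and the fact that $2\beta<1$,
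\begin{equation}\label{boot}
\bE\sum_{l\leq k<2l}\one_{\{w_k>p_c\}}\cE(I_k)^\beta\leq C\sqrt l\;\bE\left[W_l\,\cE(I_{2l})^\beta\right]\leq Cl^{1/2+\beta}\log(2l)\,J_{2l}^{1/2+\beta}.
\end{equation}
Inserting this into (\ref{energy}) with $R=0$ gives $J_n\leq C+CJ_n^{1/2+\beta}$. Since $J_n$ is finite and $1/2+\beta<1$, the sequence $J_n$ is bounded. The last two claims now follow from (\ref{boot}) and (\ref{energy}). Lemma \ref{touch} with $J=K^{7/4}$ and Markov's inequality give $\bP(W_n>K)\leq CK^{-7/4}$, which proves the first claim. The second follows from (\ref{window}) with $f=1$.
\end{proof}

For $v\notin S$, we call the pair $(S,v)$ \emph{$(\gamma,R)$-sparse} if
\begin{equation}\label{sparse}
\sum_{y\in S:\,|y-v|>R}\la y-v\ra^{2-d}\leq\gamma\qquad\text{and}\qquad\sum_{y\in S}\la y-v\ra^{4-d}\leq\gamma/\ep.
\end{equation}

\begin{lem}\label{mostsparse}
Fix $\eta,\gamma>0$, and let $h=\eta\ep^2/C_{\rm vol}$. Then $\ep\,\bE\sum_{k\geq0}e^{-hk}\one_{\{w_k>p_c\}}\leq C_\eta$, and
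\[\lim_{R\to\infty}\limsup_{\ep\to0}\ \ep\,\bE\sum_{k\geq0}e^{-hk}\one_{\{w_k>p_c,\ (I_k,v_{k+1})\text{ is not }(\gamma,R)\text{-sparse}\}}=0.\]
\end{lem}
\begin{proof}
A dyadic window $[n,2n)$ contributes at most $C\ep\sqrt ne^{-hn}$ to either expression. This proves the first claim. It also reduces the second to windows for which $\ep^2n$ lies in a fixed compact subset of $(0,\infty)$. In such a window, by (\ref{beta}) and Proposition \ref{apriori}, the expected number of failures of the second condition in (\ref{sparse}) is at most $C\gamma^{-1}\ep n^{1/2+\beta}\log n=o(\sqrt n)$. For $R\geq2L$, the first condition can fail at $k$ only if $x_k$ belongs to
\[V:=\Big\{x\in I_{2n}:\sum_{y\in I_{2n}:\,|y-x|\geq R/2}\la y-x\ra^{2-d}>c\gamma\Big\}.\]
Proposition \ref{apriori} gives $\bE|V|\leq C\gamma^{-1}n(R^{6-d}+o(1))$. By (\ref{window}) and H\"older's inequality, the expected number of these failures is at most $C\sqrt n\,(\bE|V|/n)^{1/3}$.
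\end{proof}

Let $\cI_\lambda$ be the initial part of $\cI$ formed by the ponds whose outlets have weight greater than $p(\lambda)$, together with the edges joining them. We finish this section by showing that $\cI_\Lambda$ is negligible when $\Lambda$ is large.

\begin{lem}\label{early}
For every $\zeta>0$,
\[\lim_{\Lambda\to\infty}\limsup_{\ep\to0}\bP\Big(\ep^2|\cI_\Lambda|+\ep\,\mathrm{diam}(\cI_\Lambda)+\ep^{1/2}\max_{x\in\cI_\Lambda}|x|>\zeta\Big)=0.\]
\end{lem}
\begin{proof}
Let $n$ be a power of two, let $K$ be large, and suppose that $s=K/\sqrt n$ is small. Given $\cF_j$, a step with $w_j\leq p_c+s$ is an outlet with probability at most $\theta(w_j)\leq Cs$. By Lemma \ref{hazard} and Proposition \ref{apriori}, the expected number of outlets $j\in[n,2n)$ with $w_j\leq p_c+s$ and $A_j\in\mathcal{A}$ is therefore at most
\begin{equation}\label{count}
Cs^2\sqrt n\ \sup_{S,v}\ \sup_{p_c\leq p\leq p_c+s}\bE_p^S\left[|\cC|;\ |\cC|\leq2n,\ \cC\in\mathcal{A}\right].
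\end{equation}
With no restriction on $\mathcal{A}$, this is at most $CK^3$ by Lemma \ref{basic}(a).

Next, let $\mathcal{A}$ consist of the graphs with intrinsic radius above $K^2\sqrt n$ or Euclidean radius above $K^3n^{1/4}$. Apply Lemma \ref{basic}(b) to the first possibility. If only the second occurs, it is witnessed by a path of length at most $K^2\sqrt n$, and we apply (\ref{thin}) and (\ref{hms}). This gives
\[\bP_p^S(|\cC|\leq2n,\ \cC\in\mathcal{A})\leq Cn^{-1/2}\left(Ke^{-cK^4}+e^{CK^3-cK^{7/2}}\right),\]
so that (\ref{count}) is at most $C/K$. We also have $\bP(W_n>K)\leq C/K$. Hence, outside an event of probability $C/K$, there are at most $K^4$ outlets in $[n,2n)$, and none has its pond in $\mathcal{A}$. These ponds and outlets then have total intrinsic diameter at most $CK^6n^{1/2}$ and total Euclidean diameter at most $CK^7n^{1/4}$.

Apply this with $K=(\ep^2n)^{-1/30}$ to all dyadic $n\in[\ep^{-2/5},\delta\ep^{-2}]$, where $\delta$ is small. The failure probabilities sum to at most $C\delta^{1/30}$. The two diameter bounds sum to at most $C\delta^{3/10}\ep^{-1}$ and $C\delta^{1/60}\ep^{-1/2}$. The ponds completed before time $2\ep^{-2/5}$ have total diameter $O(\ep^{-2/5})$ in both senses. Finally, since $(W_n)$ is tight, the probability that some step after time $\delta\ep^{-2}$ has weight above $p(\Lambda)$ tends to zero as $\Lambda\to\infty$, uniformly in small $\ep$.
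\end{proof}

\section{Clusters beside a sparse obstacle}\label{obst}

Following Aizenman and Barsky \cite{AB}, we replace connections to infinity by connections to a ghost field. Fix $\eta>0$, set $h=\eta\ep^2/C_{\rm vol}$, and declare each vertex a ghost independently with probability $1-e^{-h}$. Throughout this section, $p=p(\lambda)$ with $\lambda\in[0,\Lambda]$, and $F:\K^\bullet\to[0,1]$ is Lipschitz. Constants may depend on $\eta$, $\Lambda$ and $F$. Define
\begin{align*}
M^S(v)&:=\bP_p^S(\cC(v)\text{ contains a ghost}),\\
H(S,v;F)&:=\bE_p^S\Big[e^{-h|\cC|}\sum_{x\in\cC}F([\cC],x)\sum_{y\sim x}M^{S\cup\cC}(y)\Big],\\
\Pi_\lambda(F)&:=\N\Big[e^{-(\eta+\lambda^2/2)m}\int F(T,x)\mu_T(dx)\Big].
\end{align*}
Here $\cC=\cC(v)$, infinite clusters contribute nothing to $H$, and $M^S(y)=0$ for $y\in S$. Note that $\Pi_\lambda(1)=(\lambda^2+2\eta)^{-1/2}$. Since $H(S,v;1)$ is the expected number of closed edges pivotal for joining $v$ to a ghost, Russo's formula (see \cite{AB}) reads
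\begin{equation}\label{russo}
\frac{d}{d\lambda}\,\ep^{-1}M^S(v)=\frac{b}{1-p}H(S,v;1).
\end{equation}
The aim of the section is the following result.

\begin{prop}\label{onestep}
For each $\lambda$, $F$ and $\delta>0$, there is a $\gamma>0$ such that, for every $R$,
\[\limsup_{\ep\to0}\ \sup_{(S,v)\ (\gamma,R)\text{-sparse}}\left|\frac{b}{1-p}H(S,v;F)-\ep^{-1}M^S(v)\,\Pi_\lambda(F)\right|\leq\delta.\]
\end{prop}

By Lemma \ref{basic}(a), uniformly in $S$ and $v$,
\begin{equation}\label{crude}
M^S(v)\leq C\ep,\qquad \ep\,\bE^S_p\left[|\cC|e^{-h|\cC|}\right]\leq C,\qquad H(S,v;F)\leq C.
\end{equation}
Clusters with $\ep^2|\cC|\notin[\delta,1/\delta]$ contribute at most $C\sqrt\delta$ to the middle expression. Moreover, for every $\delta>0$ there is a $K$ such that
\begin{equation}\label{radcut}
\bE_p^S\left[\left(\ep^{-1}+\ep|\cC|\right)e^{-h|\cC|};\ \rad>K/\ep\right]\leq\delta.
\end{equation}
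To see this, use Lemma \ref{basic}(b) when $\ep^2|\cC|\leq\sqrt K$, and the exponential factor otherwise. The next two lemmas control the effect of enlarging the obstacle.

\begin{lem}\label{locM}
For every $\delta>0$ there is a $C_\delta$ such that, for all $S'\subseteq S$ and all $v$,
\[0\leq M^{S'}(v)-M^S(v)\leq\delta\ep+C_\delta\,\ep\sum_{z\in S\setminus S'}\la z-v\ra^{2-d}.\]
\end{lem}
\begin{proof}
By (\ref{crude}), we may assume that $v\notin S$. The difference is the probability that the cluster $A$ of $v$ off $S$ contains no ghost, while $v$ is joined to a ghost off $S'$. By (\ref{radcut}), at a cost of $\delta\ep$ we may assume that $A$ has radius at most $K/\ep$. On a path to the ghost, the vertex $z$ that follows the last visit to $A$ lies in $S\setminus S'$. Using a geodesic of $A$, we find a path of length at most $K/\ep+1$ from $v$ to $z$, edge-disjoint from a path joining $z$ to a ghost. The result follows from the BK inequality, (\ref{thin}) and (\ref{crude}).
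\end{proof}

\begin{lem}\label{locC}
For every $\delta\in(0,1)$ there is a $\gamma>0$ such that the following holds for small $\ep$. Suppose that $S'\subseteq S$, $v\notin S$ and $\sum_{z\in S\setminus S'}\la z-v\ra^{2-d}\leq\gamma$. Let $A\subseteq A'$ be the $p$-clusters of $v$ off $S$ and off $S'$. Then, outside an event of probability $\delta\ep$, either $\ep^2|A'|<\delta$, or $\ep^2|A|>1/\delta$, or
\[\ep^2|A'\setminus A|\leq\delta\qquad\text{and}\qquad\max_{x\in A}d_{\K^\bullet}\left(([A],x),([A'],x)\right)\leq C\delta.\]
\end{lem}
\begin{proof}
If $\ep^2|A|\leq1/\delta$ and $\ep^2|A'\setminus A|>\delta$, then with conditional probability at least $c_\delta>0$ there is a ghost in $A'$ but none in $A$. By Lemma \ref{locM}, this case has probability at most $\delta\ep/2$ when $\gamma$ is small. It remains to prove the metric estimate on the event
\[E:=\{\delta\leq\ep^2|A'|\leq2/\delta,\ \ep^2|A'\setminus A|\leq\delta\}.\]
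The graph $A$ is a function of $A'$. So, by Lemma \ref{tilt}, it suffices to show that at $p=p_c$ the estimate fails on $E$ with probability at most $\delta'\ep$, for any prescribed $\delta'>0$.

Let $r=\lceil\alpha/\ep\rceil$ with $\alpha\leq\delta$, and mark vertices independently with probability $1-e^{-Q\ep^2}$. We will choose $\alpha$, $Q$ and $\gamma$, in that order, so that each of the following properties fails on $E$ with probability at most $\delta'\ep/3$.
\begin{itemize}
\item[(i)] Every path in $A'$ of length at most $3r$ has Euclidean diameter at most $\delta\ep^{-1/2}$.
\item[(ii)] In each of $A$ and $A'$, every vertex is within intrinsic distance $3r$ of $v$ or of a marked vertex.
\item[(iii)] Every simple path in $A'$ from $v$ to a marked vertex avoids $S$.
\end{itemize}
If (i) fails on $E$, then it fails in the unrestricted cluster of $v$, which has at least $\delta\ep^{-2}$ vertices. By Theorem \ref{input}(a), this is sufficiently unlikely when $\alpha$ is small.

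For (ii), consider either cluster. By Lemma \ref{basic}(b), we may assume that its radius is at most $K/\ep$, with $K$ depending only on $\delta$ and $\delta'$. Call a vertex $u$ at intrinsic distance $i$ from $v$ bare if, once $B(v,i-1)$ is deleted, its cluster has radius at least $r$ but no mark within distance $r$ of $u$. Given the exploration up to level $i$, Lemma \ref{basic} shows that $u$ is bare with probability at most $Cr^{-1}(e^{-c\alpha^2\sqrt Q}+e^{-\sqrt Q})$. Here we have split according to whether the ball about $u$ has more than $Q^{-1/2}\ep^{-2}$ vertices. If $x$ violates (ii), then the $r$ vertices on a geodesic from $v$ to $x$ whose distance from $x$ lies in $[r,2r)$ are all bare. By (\ref{kn}) and Markov's inequality, this has probability at most
\[CK\alpha^{-2}\ep\left(e^{-c\alpha^2\sqrt Q}+e^{-\sqrt Q}\right),\]
which is small enough for large $Q$. Finally, by the BK inequality, (iii) fails with probability at most $C\sqrt Q\,\ep\sum_{z\in S\setminus S'}\tau_{p_c}(z-v)\leq C\gamma\sqrt Q\,\ep$.

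Suppose that $E$ and (i)--(iii) hold, and let $V$ consist of $v$ and the marked vertices of $A'$. Any vertex on a simple path between two points of $V$ lies on a simple path from $v$ to one of them. By (iii), every simple path in $A'$ between points of $V$ therefore lies in $A$. Consequently, $A$ and $A'$ induce the same graph distances and the same effective resistances on $V$. Resistance is bounded by graph distance, so (ii) implies that $|d_A-d_{A'}|$ and $|R_A-R_{A'}|$ are at most $12r$ on $A$. Also $A$ is $3r$-dense in $A'$, the spatial maps are controlled by (i), and both the counting and degree measures differ by at most $C\delta\ep^{-2}$ in total variation. This proves the metric estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onestep}]
We begin by making the last factor in $H$ local. Let $\cC_\ell(x)$ be the cluster of $x$ inside $x+[-\ell,\ell]^d$, and set
\[g_\ell^\ep(x):=\ep^{-1}\sum_{y\sim x}M^{\cC_\ell(x)}(y),\qquad H_\ell(S,v;F):=\ep\,\bE^S_p\Big[e^{-h|\cC|}\sum_{x\in\cC}g^\ep_\ell(x)F([\cC],x)\Big].\]
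Then $g^\ep_\ell$ is a local function bounded by $C$. By Lemma \ref{locM}, (\ref{crude}) and (\ref{radcut}), for any $\delta_1>0$ there is a $K$ with
\[|H-H_\ell|\leq C\delta_1+C_{\delta_1}\ep\,\bE_p^S\Big[\sum_{x\in\cC}\ \sum_{z\in(S\cup\cC)\setminus\cC_\ell(x)}\la x-z\ra^{2-d};\ \rad\leq K/\ep\Big].\]
For $z\in S$, we apply (\ref{thin}) to a geodesic from $v$ to $x$. For $z\in\cC$, let $u$ be the last common ancestor of $x$ and $z$ in a breadth-first spanning tree. Then $u$ is joined to $v$, $x$ and $z$ by edge-disjoint paths of length at most $K/\ep$, and the last two paths do not both stay in $x+[-\ell,\ell]^d$. By (\ref{thin}), the BK inequality and (\ref{kn}),
\begin{equation}\label{Hl}
|H-H_\ell|(S,v;F)\leq C\delta_1+C_{\delta_1}\Big(t(\ell)+\ep\sum_{z\in S}\la z-v\ra^{4-d}\Big).
\end{equation}
Here $t(\ell)=\sum_{x,z}\la x-z\ra^{2-d}\bP_{p_c}(D_{x,z,\ell})$, where $D_{x,z,\ell}$ is the event that there are edge-disjoint open paths from $0$ to $x$ and $z$ that do not both stay in $x+[-\ell,\ell]^d$. Critical clusters are finite, and $\sum_{x,z}\la x\ra^{2-d}\la z\ra^{2-d}\la x-z\ra^{2-d}<\infty$. So $t(\ell)\to0$ by dominated convergence.

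We next treat a fixed finite set $S$. By (\ref{russo}) and (\ref{crude}), the functions $\lambda\mapsto\ep^{-1}M^S(v)$ are locally bounded and locally Lipschitz, uniformly in $\ep$. Pass to a subsequence along which they converge on $[0,\infty)$, for all finite $S$ and all $v$, to limits $M_\lambda(S,v)$. Then $g^\ep_\ell$ converges uniformly to $g_\ell(x)=\sum_{y\sim x}M_\lambda(\cC_\ell(x),y)$, which decreases in $\ell$. Proposition \ref{nearcrit} and the remark following (\ref{crude}) give
\[H_\ell(S,v;F)\to c_0C_{\rm vol}\,\kappa(S,v)\,\nu(g_\ell)\,\Pi_\lambda(F).\]
By (\ref{Hl}), it follows that
\begin{equation}\label{Hlim}
H(S,v;F)\to\kappa(S,v)\,a_\lambda\,\Pi_\lambda(F),\qquad a_\lambda:=c_0C_{\rm vol}\lim_{\ell\to\infty}\nu(g_\ell).
\end{equation}
At $\lambda=0$, Proposition \ref{nearcrit} and the critical volume tail give $M_0(S,v)=\kappa(S,v)c_0\sqrt{2\eta}$. Integrating (\ref{russo}) and using (\ref{Hlim}), we deduce that
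\[M_\lambda(S,v)=\kappa(S,v)M_\lambda\]
for all $\lambda\geq0$, where $M_\lambda:=M_\lambda(\emptyset,0)>0$. Substituting this into the definition of $g_\ell$ shows that $ba_\lambda/(1-p_c)=aM_\lambda$, with $a$ independent of $\lambda$. Thus (\ref{russo}) becomes
\[\frac{d}{d\lambda}M_\lambda=a\,(\lambda^2+2\eta)^{-1/2}M_\lambda,\]
and $M_\lambda$ is of order $\lambda^a$ as $\lambda\to\infty$. On the other hand, (\ref{mf}) and Lemma \ref{basic}(a) give $c\lambda\leq M_\lambda\leq C(\lambda+\sqrt\eta)$, with constants depending only on the lattice. Hence $a=1$. Since every sequence has a subsequence of the above kind, we have proved that
\begin{equation}\label{fixedS}
\frac b{1-p}H(S,v;F)-\ep^{-1}M^S(v)\Pi_\lambda(F)\to0
\end{equation}
for every fixed finite $S$.

Finally, let $(S,v)$ be $(\gamma,R)$-sparse, and set $S'=\{z\in S:|z-v|\leq R\}$. Up to translation there are finitely many possible pairs $(S',v)$, so (\ref{fixedS}) holds uniformly over them. We need only compare $S$ with $S'$. For $M$, this is Lemma \ref{locM}. For $H$, first choose $\delta_1$ and then $\ell$, so that the right-hand side of (\ref{Hl}) is small for both sets once $\gamma$ is small. Then apply Lemma \ref{locC} with a parameter $\delta_2$. The values of $g_\ell^\ep(x)$ computed in $A$ and in $A'$ agree unless $x+[-\ell,\ell]^d$ meets $A'\setminus A$. Since $\bP(\ep^2|A'|\geq\delta_2)\leq C\ep\delta_2^{-1/2}$, we obtain
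\[|H_\ell(S,v;F)-H_\ell(S',v;F)|\leq C_\ell\sqrt{\delta_2}.\]
Choosing $\delta_2$ and then $\gamma$ small completes the proof. None of these choices depends on $R$.
\end{proof}

\section{Convergence of the cluster and the random walk}\label{conv}

For each step $j$, define $\lambda_j$ by $w_j=p(\lambda_j)$, and set $\xi_j=(\lambda_j,[A_j],x_j)$.

\begin{prop}\label{poisson}
For $0<\lambda_0<\Lambda$, the point process of those $\xi_j$ for which $j$ is an outlet and $\lambda_j\in[\lambda_0,\Lambda]$ converges in distribution, as a finite measure on $[\lambda_0,\Lambda]\times\K^\bullet$, to the Poisson process with intensity (\ref{intensity}) on that set.
\end{prop}
\begin{proof}
Introduce the ghosts of Section \ref{obst}, and let $v_\sigma$ be the first ghost to be invaded. Call $j<\sigma$ a ghost outlet if $w_j>w_i$ for all $j<i<\sigma$. Given $\cF_j$, this has probability $e^{-hj}M^{I_j}(v_{j+1})$, evaluated at the parameter $w_j$. If $j$ is a ghost outlet, the earlier ones are the positive terms of the sequence $j^-,(j^-)^-,\dots$.

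Let $F:[\lambda_0,\Lambda]\times\K^\bullet\to[0,1]$ be Lipschitz. Extend it by zero to other values of $\lambda$, and write $F_\lambda=F(\lambda,\cdot)$. Define $\cF_k$-measurable variables by $Z_0=1$ and $Z_k=Z_{k^-}(1-F(\xi_k))$. For $\lambda\in[\lambda_0,\Lambda]$, set
\[\Psi(\lambda):=\bE\prod_{j\text{ ghost outlet}:\,\lambda_j>\lambda}(1-F(\xi_j)).\]
We evaluate this in two ways. Decomposing according to the last $k<\sigma$ with $w_k>p(\lambda)$ gives
\begin{equation}\label{psi1}
\Psi(\lambda)=\bE\sum_{k\geq0}\one_{\{w_k>p(\lambda)\}}e^{-hk}Z_k\,M^{I_k}(v_{k+1}),
\end{equation}
with $M$ evaluated at $p(\lambda)$. Alternatively, one minus the product is the sum of $Z_{j^-}F(\xi_j)$ over the same ghost outlets. By Lemma \ref{hazard},
\begin{equation}\label{psi2}
1-\Psi(\lambda)=\int_\lambda^\Lambda\bE\sum_{k\geq0}\one_{\{w_k>p(t)\}}e^{-hk}Z_k\,\frac{b\ep}{1-p(t)}H(I_k,v_{k+1};F_t)\,dt,
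\end{equation}
with $H$ evaluated at $p(t)$.

Use (\ref{psi1}) to compare the integrand in (\ref{psi2}) with $\Pi_t(F_t)\Psi(t)$, term by term. Given $\delta>0$, choose $\gamma$ by Proposition \ref{onestep}. By the first bound in Lemma \ref{mostsparse}, the $(\gamma,R)$-sparse pairs contribute at most $C\delta$ to the difference as $\ep\to0$, whatever the value of $R$. By (\ref{crude}) and the second part of that lemma, the other pairs contribute at most $\delta$ when $R$ is large. So the difference tends to zero for each $t$, and it is uniformly bounded. Hence
\[1-\Psi(\lambda)=\int_\lambda^\Lambda\Pi_t(F_t)\Psi(t)\,dt+o(1),\]
uniformly in $\lambda$. By Gronwall's lemma,
\[\Psi(\lambda_0)\to\exp\Big(-\int_{\lambda_0}^\Lambda\Pi_t(F_t)\,dt\Big).\]

It remains to remove the ghosts. Suppose that no step after time $K\ep^{-2}$ has weight at least $p(\lambda_0)$, and that $\sigma>K\ep^{-2}$. Then the outlets and the ghost outlets of weight at least $p(\lambda_0)$ coincide. By Proposition \ref{apriori}, the probability of this event tends to one as $\eta\to0$ and then $K\to\infty$, uniformly in small $\ep$. Thus the expectation of $\prod(1-F(\xi_j))$ over the true outlets converges to the same expression with $\eta=0$, which is the generating functional of the stated Poisson process. Functionals of this form, with $F$ Lipschitz, are closed under multiplication and generate the weak topology on finite point measures. They therefore determine convergence in distribution.
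\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Let $\cT_\lambda$ be the compact part of $\cT$ formed by $\rho$ and the trees with $\lambda_i>\lambda$. Mark it at the point where it is attached to the rest of $\cT$, and mark $\cI_\lambda$ in the same way. Outlets are bridges of $\cI$. Hence graph distances and resistances inside a pond can be computed in the pond alone, and both add along the chain. Each outlet contributes one edge, of bounded Euclidean length.

Gluing finitely many marked spaces in a given order is a continuous operation. So Proposition \ref{poisson} shows that the rescaled chain of ponds with $\lambda_j\in(\lambda,\Lambda]$ converges to the corresponding chain of trees. As the limit has $\Delta=0$, the convergence holds for both metrics and both measures. By Lemma \ref{early}, the omitted part $\cI_\Lambda$ is negligible as $\Lambda\to\infty$. This applies also to resistance and degree measure, since $R_\cI\leq d_\cI$ and degrees are bounded. Likewise, $\cT_\Lambda$ shrinks to $\rho$. Therefore $[\cI_\lambda]\to\cT_\lambda$ in distribution in $\K^\bullet$, jointly for $\lambda\in\{1,1/2,1/3,\dots\}$.

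Given $\lambda_i$, the distance from the root of $T_i$ to $x_i$ is exponential with rate $\lambda_i$. Hence the distance from $\rho$ to the marked point of $\cT_\lambda$ diverges as $\lambda\to0$. When $\lambda$ is small, any given rescaled ball about the origin in $\cI$, for either metric, is thus contained in $\cI_\lambda$ with high probability. This gives convergence in the spatial Gromov-Hausdorff-vague topology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walk}]
We apply \cite{Cr18}, Theorem 7.1, which says the following. Suppose that measured resistance metric spaces $(F_n,R_n,\mu_n,\phi_n,\rho_n)$ converge to another such space in the spatial Gromov-Hausdorff-vague topology, and that
\begin{equation}\label{nonexp}
\lim_{r\to\infty}\liminf_{n\to\infty}R_n\left(\rho_n,B_{R_n}(\rho_n,r)^c\right)=\infty.
\end{equation}
Then the images under $\phi_n$ of the associated Markov processes, started from the roots, converge in law.

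Take $\ep=n^{-1/3}$, and equip $\cI$ with its rescaled resistance and degree measure. By Skorohod's representation theorem, we may assume that $[\cI_{1/k}]\to\cT_{1/k}$ for every $k$, almost surely. If $r$ exceeds the diameter of $\cT_{1/k}$, then for large $n$ every path from the origin that leaves the ball of radius $r$ passes through the marked point of $\cI_{1/k}$. The limit inferior in (\ref{nonexp}) is then at least the distance from $\rho$ to the marked point of $\cT_{1/k}$. This distance diverges with $k$, so (\ref{nonexp}) holds.

The process associated with the rescaled cluster is $X_{N(C_*nt)}$, where $N$ is an independent unit rate Poisson process. The process associated with the limit is $X^\cT$. Since $\phi(X^\cT)$ is continuous, the law of large numbers allows us to replace $N(C_*nt)$ by $\lfloor C_*nt\rfloor$.
\end{proof}

We close with two remarks. First, the rescaled graph distance from the origin can be added to the spatial map as an extra coordinate. The same proof then shows that $n^{-1/3}d_\cI(0,X_n)$ converges in distribution to $C_{\rm chem}\,d_\cT(\rho,X^\cT_{1/C_*})$.

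Secondly, the difference between $\cT$ and the tree associated with the incipient infinite cluster is visible in the first moment, as it is in \cite{AGHS}. The length of the spine of $\cT$ inside $\cT_\lambda$ is exponential with rate $\lambda$. So the parameter $\lambda(t)$ of the tree crossed by the spine at height $t$ is exponential with rate $t$. The mean mass attached there, at distance $s$ from the spine, has density $\bE e^{-\lambda(t)s}=t/(t+s)$. Therefore
\[\bE\,\mu_\cT\left(B(\rho,r)\right)=\int_0^r\int_0^{r-t}\frac t{t+s}\,ds\,dt=\frac{r^2}4.\]
For $\N$ conditioned on survival, which has the same small-scale structure, the density is $1$ and the mean volume is $r^2/2$.

\begin{thebibliography}{99}

\bibitem{AS}
R.~Abraham and L.~Serlet, \emph{Poisson snake and fragmentation}, Electron. J. Probab. \textbf{7} (2002), no.~17.

\bibitem{AGK}
L.~Addario-Berry, S.~Griffiths and R.~J. Kang, \emph{Invasion percolation on the Poisson-weighted infinite tree}, Ann. Appl. Probab. \textbf{22} (2012), 931--970.

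\bibitem{AB}
M.~Aizenman and D.~J. Barsky, \emph{Sharpness of the phase transition in percolation models}, Comm. Math. Phys. \textbf{108} (1987), 489--526.

\bibitem{AN}
M.~Aizenman and C.~M. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Statist. Phys. \textbf{36} (1984), 107--143.

\bibitem{AP}
D.~Aldous and J.~Pitman, \emph{The standard additive coalescent}, Ann. Probab. \textbf{26} (1998), 1703--1726.

\bibitem{AGHS}
O.~Angel, J.~Goodman, F.~den Hollander and G.~Slade, \emph{Invasion percolation on regular trees}, Ann. Probab. \textbf{36} (2008), 420--466.

\bibitem{AGM}
O.~Angel, J.~Goodman and M.~Merle, \emph{Scaling limit of the invasion percolation cluster on a regular tree}, Ann. Probab. \textbf{41} (2013), 229--261.

\bibitem{ASS}
A.~Asselah, B.~Schapira and P.~Sousi, \emph{Capacity in high dimensional percolation}, preprint, 2025.

\bibitem{ALW}
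S.~Athreya, W.~L\"ohr and A.~Winter, \emph{Invariance principle for variable speed random walks on trees}, Ann. Probab. \textbf{45} (2017), 625--667.

\bibitem{BH}
A.~Blanc-Renaudie and T.~Hutchcroft, \emph{Super-Brownian limits and the $k$-point function for high-dimensional percolation}, arXiv:2607.22387.

\bibitem{CCF}
M.~Cabezas, D.~A. Croydon and A.~Fribergh, \emph{Scaling limits of random walks on critical percolation clusters}, arXiv:2612.14042.

\bibitem{CCN}
J.~T. Chayes, L.~Chayes and C.~M. Newman, \emph{The stochastic geometry of invasion percolation}, Comm. Math. Phys. \textbf{101} (1985), 383--407.

\bibitem{Cr10}
D.~A. Croydon, \emph{Scaling limits for simple random walks on random ordered graph trees}, Adv. in Appl. Probab. \textbf{42} (2010), 528--558.

\bibitem{Cr18}
D.~A. Croydon, \emph{Scaling limits of stochastic processes associated with resistance forms}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{54} (2018), 1939--1968.

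\bibitem{DHS}
M.~Damron, J.~Hanson and P.~Sosoe, \emph{Subdiffusivity of random walk on the 2D invasion percolation cluster}, Stochastic Process. Appl. \textbf{123} (2013), 3588--3621.

\bibitem{DMMY}
I.~Dankovi\'c, M.~Markering, J.~Miller and Y.~Yuan, \emph{The scaling limit of random walk and the intrinsic metric on planar critical percolation}, arXiv:2604.14122.

\bibitem{GPS}
C.~Garban, G.~Pete and O.~Schramm, \emph{The scaling limits of the minimal spanning tree and invasion percolation in the plane}, Ann. Probab. \textbf{46} (2018), 3501--3557.

\bibitem{HPS}
O.~H\"aggstr\"om, Y.~Peres and R.~H. Schonmann, \emph{Percolation on transitive graphs as a coalescent process: relentless merging followed by simultaneous uniqueness}, Perplexing problems in probability, Birkh\"auser, Boston, 1999, pp.~69--90.

\bibitem{vdH}
R.~van der Hofstad, \emph{Infinite canonical super-Brownian motion and scaling limits}, Comm. Math. Phys. \textbf{265} (2006), 547--583.

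\bibitem{HMS}
T.~Hutchcroft, E.~Michta and G.~Slade, \emph{High-dimensional near-critical percolation and the torus plateau}, Ann. Probab. \textbf{51} (2023), 580--625.

\bibitem{KN}
G.~Kozma and A.~Nachmias, \emph{The Alexander-Orbach conjecture holds in high dimensions}, Invent. Math. \textbf{178} (2009), 635--654.

\bibitem{NP}
A.~Nachmias and Y.~Peres, \emph{Critical random graphs: diameter and mixing time}, Ann. Probab. \textbf{36} (2008), 1267--1286.

\bibitem{WW}
D.~Wilkinson and J.~F. Willemsen, \emph{Invasion percolation: a new form of percolation theory}, J. Phys. A \textbf{16} (1983), 3365--3376.

\bibitem{MSF}
\emph{The minimal spanning forest is disconnected in high dimensions}, arXiv:2612.09960.

\end{thebibliography}
\end{document}
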